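\documentclass[letterpaper,10pt]{article}
\usepackage{amsthm,amsmath,amsfonts,amssymb}

\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{rem}[thm]{Remark}
\newtheorem{conj}[thm]{Conjecture}

\newcommand{\F}{\mathbb{F}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\mU}{\mathcal{U}}
\newcommand{\Cay}{\mathrm{Cay}}
\newcommand{\Tr}{\mathrm{Tr}}

\title{A note on cyclic Ramsey graphs}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}
\maketitle

\begin{abstract}
We show that for every $n$ there is a triangle-free \emph{circulant} graph on
$n$ vertices with independence number $n^{1/2+o(1)}$. The exponent $1/2$ is
best possible, and improves the exponent $2/3$ previously known for
vertex-transitive graphs.
\end{abstract}

\section{Introduction}
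The smallest independence number of a triangle-free graph on $n$ vertices has
order $\sqrt{n\log n}$, by theorems of Ajtai, Koml\'os and Szemer\'edi
\cite{AKS} and of Kim \cite{Kim}; see \cite{HHKP} for the best known
construction. Alon, Ben-Shimon and Krivelevich \cite{ABK} proved that this
order is attained by regular graphs, for every $n$. It is natural to ask what
happens when regularity is strengthened to symmetry. A vertex-transitive graph
of prime order is a \emph{circulant}, that is, a Cayley graph of a cyclic
group, so an answer for every $n$ has to deal with circulants. These graphs
also supply many of the best lower bounds for small Ramsey numbers \cite{Rad}.

For symmetric graphs even the exponent was open. As far as we know, the best
bound for triangle-free vertex-transitive graphs was $O(n^{2/3})$, achieved in
1994 by Alon's Cayley graphs of $\Z_2^N$ \cite{Alo94}. His proof uses
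eigenvalues, and these cannot give more, because the Lov\'asz
$\vartheta$-function of every triangle-free graph is $\Omega(n^{2/3})$ (see
\cite{Alo94}). Random Cayley graphs are hard to analyze in this range, as a
set of vertices may have few distinct differences. The bound
$\widetilde O(p^{-3/2})$ of Alon and Pham \cite{AP} on their independence
number gives about $n^{3/4}$ at the relevant density $p\approx n^{-1/2}$. Here
we show that the correct exponent is $1/2$.

\begin{thm}\label{t:main}
There is a constant $C$ such that for every $n$ some triangle-free circulant
graph $G$ on $n$ vertices satisfies
$\alpha(G)\leq\sqrt n\,e^{C\sqrt{\log n}}$.
\end{thm}

The method applies to other groups, and for binary groups it loses less.

\begin{thm}\label{t:other}
\begin{enumerate}
\item[(i)] For $n=2^N$, the group $\Z_2^N$ has a triangle-free Cayley graph
with independence number at most $\sqrt n\,e^{O((\log\log n)^3)}$.
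\item[(ii)] An abelian group of order $n$ that is generated by
$o(\log n/\log\log n)$ elements has a triangle-free Cayley graph with
independence number $n^{1/2+o(1)}$.
\end{enumerate}
\end{thm}

Some assumption on the group is needed, since in a Cayley graph of $\Z_3^N$
every edge lies in a triangle.

Following the convention of \cite{ABK}, write $R(k,t)$ for the largest order
of a $K_k$-free graph with independence number less than $t$. Write
$R^{\mathrm{cyc}}(k,t)$ for the same maximum taken over circulants. Theorem
\ref{t:main} gives $R^{\mathrm{cyc}}(3,t)\geq t^2e^{-O(\sqrt{\log t})}$, and so
$R^{\mathrm{cyc}}(3,t)=R(3,t)^{1-o(1)}$.

The proof rests on a lifting step. It turns a triangle-free Cayley graph of a
vector space into one of a space of much larger dimension, while the ratio
$\alpha/\sqrt n$ grows only slightly. We pull the small graph back along
several homomorphisms, chosen so that no set of the relevant size shrinks much
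under all of them, and then destroy the new triangles by a random deletion of
generators. The homomorphisms are randomized versions of the expanders of
Guruswami, Umans and Vadhan \cite{GUV} and of Kalev and Ta-Shma \cite{KT}. The
idea of beating eigenvalue bounds by repeated extraction is due to Wigderson
and Zuckerman \cite{WZ}, and triangle-free graphs glued from bipartite pieces
appear, for instance, in \cite{Con}. We also understand that a use of linear
extractors has been announced for Choi's problem on Cayley sum graphs, in which
triangles play no role.

\section{Proofs of Theorems \ref{t:main} and \ref{t:other}}
Edgeless graphs take care of any bounded range of $n$, so we regard $n$ as
large. Logarithms are natural unless a base is shown.

Call a subset $S$ of a finite abelian group $\Gamma$ \emph{admissible} if
$S=-S$ and no three elements of $S$, distinct or not, sum to zero. These are
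exactly the connection sets of the triangle-free Cayley graphs
$\Cay(\Gamma,S)$. A set $A$ is independent in this graph if and only if
$(A-A)\cap S=\emptyset$. Let $\beta(\Gamma)$ be the least independence number
of a triangle-free Cayley graph of $\Gamma$.

We start with the homomorphisms. Part (i) of the next lemma is a weak form of
the expansion theorems of \cite{GUV} (in the linear version of Cheraghchi
\cite{Che}) and of \cite{KT}, and the proofs are adapted from there. The
randomness is added in order to obtain part (ii).

\begin{lem}\label{l:hash}
Let $m\geq2$ and $1\leq k\leq m$, and let $q\geq2m^2$ be a prime or a power of
$2$. There is a random family $(\pi_y)_{y\in\F_q}$ of additive homomorphisms
$\F_q^m\to\F_q^k$ with the following properties.
\begin{enumerate}
\item[(i)] For every outcome and every $A\subseteq\F_q^m$ there is a $y$ with
\[
|\pi_y(A)|\geq q^{-2}\min\left\{|A|,\left(\frac{q}{2m^2}\right)^k\right\}.
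\]
\item[(ii)] For all $x\neq0$, all $y\neq z$ and all $u,v\in\F_q^k$,
\[
\Pr[\pi_y(x)=u\text{ and }\pi_z(x)=v]\leq2q^{-2k}.
\]
\end{enumerate}
\end{lem}
\begin{proof}
When proving (i) we assume that $A\neq\emptyset$ and write
$B=\bigcup_y\pi_y(A)$. Note that $|\pi_y(A)|\geq|B|/q$ for some $y$.

\emph{Case 1: $q$ is a power of $2$.} Identify $\F_q^m$ with the field
$K=\F_q[T]/(E)$, where $E$ is irreducible of degree $m$, and represent its
elements by polynomials of degree less than $m$. Let $h\geq2$ be the power of
$2$ with $q/(2m^2)<h\leq q/m^2$. Choose $c_0,\ldots,c_{k-1}\in K\setminus\{0\}$
uniformly and independently. For $x\in K$ put $x_j=c_jx^{h^j}$ and
\[
\pi_y(x)=(x_0(y),\ldots,x_{k-1}(y)).
\]
These maps are additive. If $x\neq0$, then the $x_j$ are independent uniform
nonzero polynomials. Hence the probability in (ii) is at most
$(q^{m-2}/(q^m-1))^k\leq2q^{-2k}$.

For (i) it suffices to show that $|B|<h^k$ implies $|A|\leq|B|$. Write each
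integer $0\leq i\leq|B|$ in base $h$ as $i=\sum_{j<k}i_jh^j$. By counting
coefficients, some nonzero polynomial
$P=\sum_{i=0}^{|B|}b_i\prod_jZ_j^{i_j}$ over $\F_q$ vanishes on $B$. For
$x\in A$, the polynomial $P(x_0(T),\ldots,x_{k-1}(T))$ vanishes on $\F_q$ and
has degree at most $k(h-1)(m-1)<q$, so it is zero. Reducing modulo $E$ we get
\[
\sum_{i=0}^{|B|}b_i\Bigl(\prod_jc_j^{i_j}\Bigr)x^i=0\quad\text{in }K.
\]
Thus all elements of $A$ are roots of one nonzero polynomial of degree at most
$|B|$, as required.

\emph{Case 2: $q$ is a prime.} Let $\iota$ be a uniformly random injective
linear map from $\F_q^m$ to the space of polynomials in $\F_q[T]$ of degree
less than $2m$. With $f=\iota(x)$, put
\[
\pi_y(x)=(f(y),f'(y),\ldots,f^{(k-1)}(y)).
\]
If $x\neq0$, then $f$ is a uniform nonzero polynomial. By Hermite
interpolation the event in (ii) imposes $2k$ independent linear conditions on
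$f$, so its probability is at most $q^{2m-2k}/(q^{2m}-1)\leq2q^{-2k}$.

For (i) we may assume that $|B|<(q/(2m^2))^k$. Let $D=\lceil q/(2m)\rceil-1$.
Since $\binom{D+k}{k}\geq((D+k)/k)^k>|B|$, some nonzero polynomial
$P_0(Z_0,\ldots,Z_{k-1})$ of degree at most $D$ vanishes on $B$. As long as
$P_i$ is not constant, let $j_i$ be the largest index of a variable occurring
in it, and put $P_{i+1}=\partial P_i/\partial Z_{j_i}$. As $D<q$, this sequence
reaches a nonzero constant within $D$ steps.

Write $P_i[f]=P_i(f,f',\ldots,f^{(k-1)})$. This is a polynomial in $T$ of
degree at most $D(2m-1)<q$. For $f=\iota(x)$ with $x\in A$, the polynomial
$P_0[f]$ vanishes on $\F_q$ and is therefore zero. So we can assign to $x$ an
index $i<D$ and a point $y\in\F_q$ such that
\[
P_i[f]=0\qquad\text{and}\qquad P_{i+1}[f](y)\neq0.
\]
We claim that the triple $(i,y,\pi_y(x))$ determines $x$. Suppose that another
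element of $A$, with polynomial $g\neq f$, has the same triple. Then $w=g-f$
vanishes at $y$ to an order $\nu$ with $k\leq\nu<2m\leq q$, and for $j<k$ the
derivative $w^{(j)}$ vanishes there to order exactly $\nu-j\geq1$. By Taylor's
formula, $P_i[g]-P_i[f]$ is the sum of $P_{i+1}[f]\,w^{(j_i)}$ and of terms
divisible either by $(w^{(j_i)})^2$ or by some $w^{(j)}$ with $j<j_i$. The
first term vanishes at $y$ to order exactly $\nu-j_i$, and the others to higher
order. This contradicts $P_i[g]=P_i[f]=0$. It follows that
$|A|\leq D\sum_y|\pi_y(A)|\leq q^2\max_y|\pi_y(A)|$.
\end{proof}

The lifting step needs more than a bound on the independence number. Call an
admissible set $S\subseteq\F_q^m$ \emph{$(a,t,r)$-good} if
\begin{enumerate}
\item[(P1)] $S$ is covered by a family $\mU$ of additive subgroups such that
\[
\sum_{U\in\mU}\bigl(1+|U|q^{-m/2}\bigr)\leq q^t;
\]
\item[(P2)] every $A\subseteq\F_q^m$ with $|A|\geq q^{m/2+a}$ has a nonempty
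subset $F$ with
\[
|(F-F)\cap S|\geq q^r|F|.
\]
\end{enumerate}
Property (P1) will limit the triangles created by a lift. Property (P2) implies
that $\alpha(\Cay(\F_q^m,S))<q^{m/2+a}$, and it is robust enough to survive the
deletion of generators.

\begin{prop}\label{p:lift}
Let $m'<m$ be positive even integers, and let $q\geq\max\{100,2m^2\}$ be a
prime or a power of $2$. Let $t$ be a positive integer, let $r\geq2$, and
suppose that
\begin{equation}\label{e:room}
(2m^2)^m\leq q^{m'/2-a-2}.
\end{equation}
If $\F_q^{m'}$ has an $(a,\,t,\,r+6t+10)$-good set, then $\F_q^m$ has an
$(a+2,\,t+2,\,r)$-good set.
\end{prop}
\begin{proof}
Let $S'$ be the given set and $\mU$ its covering family. Put $r'=r+6t+10$ and
$\Delta=q^{2t+3}$. Apply Lemma \ref{l:hash} with $k=(m+m')/2$, and write
$\F_q^k=\F_q^{(m-m')/2}\times\F_q^{m'}$. For $y\in\F_q$ and $U\in\mU$ define
\[
S_y=\pi_y^{-1}(\{0\}\times S'),\qquad
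W_{y,U}=\pi_y^{-1}(\{0\}\times U),\qquad S^*=\bigcup_yS_y.
\]
Each $S_y$ is admissible, and is covered by the subgroups $W_{y,U}$.

\emph{Fixing the homomorphisms.} Summing Lemma \ref{l:hash}(ii) over $v$ gives
$\Pr[\pi_y(x)=u]\leq2q^{-k}$ for $x\neq0$. Hence
$\E|W_{y,U}|\leq1+2q^{m-k}|U|$, and
\[
\E\bigl(1+|W_{y,U}|q^{-m/2}\bigr)\leq2\bigl(1+|U|q^{-m'/2}\bigr).
\]
Similarly, for $y\neq z$,
\[
\E|W_{y,U}\cap W_{z,U'}|\leq1+2q^{m-2k}|U||U'|
\leq2\bigl(1+|U|q^{-m'/2}\bigr)\bigl(1+|U'|q^{-m'/2}\bigr).
\]
By (P1) and Markov's inequality we can fix an outcome for which
\begin{align}
\sum_{y}\sum_{U}\bigl(1+|W_{y,U}|q^{-m/2}\bigr)&\leq6q^{t+1}\leq q^{t+2},
\label{e:cover}\\
\sum_{y\neq z}\sum_{U,U'}|W_{y,U}\cap W_{z,U'}|&\leq6q^{2t+2}\leq\Delta.
\label{e:meet}
\end{align}
By \eqref{e:cover}, every subset of $S^*$ satisfies (P1) with parameter $t+2$.

\emph{Finding many differences.} Call a nonempty set $F\subseteq\F_q^m$
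\emph{rich} if $|(F-F)\cap S^*|\geq q^{r'}|F|$. We claim that every set $A$
with $|A|\geq q^{m/2+a+2}$ has a rich subset. By \eqref{e:room} we have
$(q/(2m^2))^k\geq q^{m/2+a+2}$, so Lemma \ref{l:hash}(i) gives a $y$ with
$|\pi_y(A)|\geq q^{m/2+a}$. By the pigeonhole principle, $\pi_y(A)$ contains a
set $\{u\}\times A'$ with $A'\subseteq\F_q^{m'}$ and $|A'|\geq q^{m'/2+a}$.
Let $F'\subseteq A'$ be given by property (P2) of $S'$, and let $F\subseteq A$
consist of one preimage of each point of $\{u\}\times F'$. Then $|F|=|F'|$, and
$\pi_y$ maps $(F-F)\cap S_y$ onto $\{0\}\times((F'-F')\cap S')$. So $F$ is
rich.

It remains to find an admissible $S\subseteq S^*$ such that
$|(F-F)\cap S|\geq q^r|F|$ for every rich $F$.

\emph{The conflict graph.} Let $X$ be obtained from $S^*$ by removing all
elements of the sets $W_{y,U}\cap W_{z,U'}$ with $y\neq z$. By \eqref{e:meet},
at most $\Delta$ elements are removed. We have $X=-X$, and each $x\in X$ lies
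in $S_y$ for a unique $y$, its \emph{label}. Define a graph $H$ on the classes
$[x]=\{x,-x\}$, $x\in X$, as follows. Distinct classes $[x]$ and $[x']$ are
adjacent if $x+x'$ or $x-x'$ lies in $S_z$ for some $z$ different from the
labels of $x$ and $x'$.

Fix $x\in X$. Every neighbor of $[x]$ has a representative in a set
$W_{y,U}\cap(W_{z,U'}-x)$ with $y\neq z$. Such a set is empty or is a coset of
$W_{y,U}\cap W_{z,U'}$. Thus, by \eqref{e:meet}, $H$ has maximum degree at most
$\Delta$.

The union $S$ of any independent set of classes is admissible. Indeed, suppose
that $x+x'+x''=0$ with $x,x',x''\in S$. The three labels are not all equal,
since each $S_y$ is admissible. So one of them, say that of $x''$, differs from
the other two. As $[x]$ and $[x']$ are not adjacent, they coincide. Now $x'=-x$
would give $x''=0\notin X$. Hence $x'=x$, and $x''=-2x$ lies in a subgroup
$W_{y,U}$, where $y$ is the label of $x$. But $x''$ also lies in some
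$W_{z,U'}$ with $z\neq y$, which contradicts $x''\in X$.

\emph{Random deletion.} Mark each class independently with probability
$1/(\Delta+1)$. Keep the marked classes that have no marked neighbor, and let
$S$ be their union, which is admissible. Each class is kept with probability at
least $1/(e(\Delta+1))\geq1/(3\Delta)$. For classes at pairwise distance at
least $3$ in $H$, these events are mutually independent.

Let $F$ be rich. The set $(F-F)\cap X$ consists of at least
$(q^{r'}|F|-\Delta)/2\geq q^{r'}|F|/4$ classes. A ball of radius $2$ in $H$ has
at most $2\Delta^2$ vertices, so at least $q^{r'}|F|/(8\Delta^2)$ of these
classes can be chosen at pairwise distance at least $3$. The expected number of
chosen classes that are kept is at least
\[
\frac{q^{r'}|F|}{24\Delta^3}=\frac{q^{r+1}|F|}{24}\geq2q^r|F|.
\]
By Chernoff's inequality,
\[
\Pr\bigl[\,|(F-F)\cap S|<q^r|F|\,\bigr]\leq e^{-q^r|F|/4}\leq q^{-2m|F|},
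\]
where we used $q^r\geq q^2\geq8m\log q$. There are at most $q^{mj}$ sets of
size $j$, and $\sum_{j\geq1}q^{-mj}<1$. So some outcome works for all rich sets
at once.
\end{proof}

\subsection{The initial graph and the iteration}
We begin the iteration with Kopparty's triangle-free Cayley graph \cite{Kop}.
To verify (P2) we pass to a random subset in which few differences repeat, a
device familiar from the study of random Cayley graphs \cite{Alo13}.

\begin{lem}\label{l:base}
Let $q\geq100$ be a prime or a power of $2$, and let $b\geq20$ be an integer.
Then $\F_q^{6b}$ has a $(5b/2,\,1,\,b/5)$-good set.
\end{lem}
\begin{proof}
Let $Q=q^b$, let $\ell$ be the characteristic, and regard the trace
$\Tr:\F_Q\to\F_\ell$ as taking values in $\{0,\ldots,\ell-1\}$. The set
$I=\{c\in\F_Q:\ell/3<\Tr(c)<2\ell/3\}$ is admissible, and $|I|\geq Q/4$ because
$\ell\neq3$. Put
\[
S_0=\{c(\theta,\theta^2,\theta^3):c\in I,\ \theta\in\F_Q\setminus\{0\}\}
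\subseteq\F_Q^3 .
\]
Any three vectors $(\theta,\theta^2,\theta^3)$ with distinct nonzero $\theta$
are linearly independent. Hence $|S_0|=(Q-1)|I|$, and three elements of $S_0$
with sum zero would have to share the same $\theta$. Since $I$ is admissible,
so is $S_0$.

The nontrivial eigenvalues of $\Cay(\F_Q^3,S_0)$ are the sums
\[
\sum_{\theta\neq0}\ \sum_{c\in I}e^{2\pi i\,\Tr(cg(\theta))/\ell},
\]
where $g$ is a nonzero polynomial of degree at most $3$ with $g(0)=0$. As $I$
is a union of cosets of the kernel of $\Tr$, the inner sum is zero unless
$g(\theta)\in\F_\ell$, which happens for at most $3\ell$ values of $\theta$. So
these eigenvalues are at most $3\ell|I|$ in absolute value. Consequently, a set
$A\subseteq\F_Q^3$ with $|A|\geq Q^{5/2}$ induces a subgraph of average degree
\[
d\geq|I|\left(\frac{(Q-1)|A|}{Q^3}-3\ell\right)\geq\frac{|A|}{8Q}.
\]

Let $F$ contain each element of $A$ independently with probability
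$|A|^{-1/2}$. For $s\in S_0$, let $\nu(s)\leq|A|$ be the number of ordered
pairs in $A$ with difference $s$. Each of these pairs meets at most two others,
so at least $\nu(s)/3$ of them are pairwise disjoint. Therefore
\[
\Pr[s\in F-F]\geq1-e^{-\nu(s)/(3|A|)}\geq\frac{\nu(s)}{6|A|}.
\]
Since $\sum_s\nu(s)=d|A|$ and $\E|F|=|A|^{1/2}$, we obtain
\[
\E|(F-F)\cap S_0|\geq\frac{|A|}{48Q}\geq\frac{Q^{1/4}}{48}\,\E|F|
>Q^{1/5}\,\E|F|.
\]
So some $F\subseteq A$, necessarily nonempty, has
$|(F-F)\cap S_0|>Q^{1/5}|F|$.

Finally, identify $\F_q^{6b}$ with $\F_Q^3\times\F_Q^3$ and take
$S=S_0\times\{0\}$. The single subgroup $U=\F_Q^3\times\{0\}$ gives (P1). A set
of size at least $q^{3b+5b/2}=Q^{11/2}$ has at least $Q^{5/2}$ elements in some
coset of $U$, which gives (P2).
\end{proof}

\begin{cor}\label{c:space}
Let $M\geq2$ be even, and let $\kappa\geq2$ and $J\geq1$ be integers with
$\kappa^J\geq M$. If $q\geq(2M^2)^{13\kappa}$ is a prime or a power of $2$,
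then
\[
\beta(\F_q^M)\leq q^{M/2+300J^2}.
\]
\end{cor}
\begin{proof}
Put $b=100J^2$. The bound is trivial for $M\leq6b$, so let $M>6b$. Set
$m_0=6b$, and $m_{j+1}=\min\{M,\kappa m_j\}$ as long as $m_j<M$. These numbers
are even and reach $M$ within $J$ steps. We show by induction that
$\F_q^{m_j}$ has an $(a_j,t_j,r_j)$-good set, where
\[
a_j=250J^2+2j,\qquad t_j=2j+1,\qquad r_j=20J^2-6j^2-10j.
\]
For $j=0$ this is Lemma \ref{l:base}. For $j<J$ we have
$r_j=r_{j+1}+6t_j+10$ and $r_{j+1}\geq4J^2\geq2$. Moreover
$a_j+2\leq252J^2\leq0.42\,m_j$, and hence
\[
q^{m_j/2-a_j-2}\geq q^{m_j/13}\geq(2M^2)^{\kappa m_j}
\geq(2m_{j+1}^2)^{m_{j+1}}.
\]
So Proposition \ref{p:lift} provides the inductive step. When $m_j=M$, property
(P2) gives $\beta(\F_q^M)<q^{M/2+a_j}\leq q^{M/2+252J^2}$.
\end{proof}

\subsection{From vector spaces to other groups}
To pass to cyclic groups we use the standard trick of writing vectors as digit
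expansions in a base so large that no carries occur.

\begin{lem}\label{l:digits}
Let $\Gamma=\Z_{n_1}\times\cdots\times\Z_{n_\rho}$, let $q$ be a prime, and let
$M$ be a positive integer with $M\leq\sum_i\lfloor\log_{3q}n_i\rfloor$. Then
$\beta(\Gamma)/|\Gamma|\leq\beta(\F_q^M)/q^M$.
\end{lem}
\begin{proof}
Let $g_i$ generate the $i$th factor. Let $\phi:\Z^M\to\Gamma$ be a homomorphism
that sends the standard basis vectors to distinct elements of the form
$(3q)^jg_i$ with $0\leq j<\lfloor\log_{3q}n_i\rfloor$. If the integers $x_j$
are not all zero and satisfy $|x_j|<3q$, then
$0<|\sum_{j<L}x_j(3q)^j|<(3q)^L$. Hence the kernel of $\phi$ contains no
nonzero vector whose coordinates are all less than $3q$ in absolute value.

Let $S\subseteq\F_q^M$ be an admissible set attaining $\beta(\F_q^M)$, and let
$\widetilde S$ be the set of integer vectors in $(-q,q)^M$ that lie in $S$
modulo $q$. If the images under $\phi$ of three vectors of $\widetilde S$
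summed to zero, then so would the vectors themselves, and so would their
reductions modulo $q$. Thus $\phi(\widetilde S)$ is admissible.

The map $\phi$ is injective on $\{0,\ldots,q-1\}^M$. In
$\Cay(\Gamma,\phi(\widetilde S))$, the image of this box, and each translate of
that image, is the vertex set of a copy of $\Cay(\F_q^M,S)$. An independent set
$A$ therefore meets each translate in at most $\beta(\F_q^M)$ points. Summing
over all translates gives $|A|q^M\leq|\Gamma|\,\beta(\F_q^M)$.
\end{proof}

We can now prove Theorem \ref{t:main}. Let $M=2\lceil\sqrt{\log n}\,\rceil$,
and use Bertrand's postulate to choose a prime $q$ with
$n^{1/M}/6\leq q\leq n^{1/M}/3$. Then $\log q=\Theta(\sqrt{\log n})$. Take
$\kappa=\lceil\sqrt M\,\rceil$ and $J=2$. Since
$\kappa\log(2M^2)=o(\log q)$, Corollary \ref{c:space} applies. Since
$(3q)^M\leq n\leq(6q)^M$, Lemma \ref{l:digits} now yields
\[
\beta(\Z_n)\leq n\,q^{-M/2+1200}\leq\sqrt n\cdot6^{M/2}q^{1200}
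=\sqrt n\,e^{O(\sqrt{\log n})}.
\]

For Theorem \ref{t:other}(i), take $q=2^h$ with
$h=\lceil26\log_2(2N^2)\rceil$, and let $M=2\lfloor N/(2h)\rfloor$, $\kappa=2$
and $J=\lceil\log_2N\rceil$. The group $\Z_2^N$ contains $\F_q^M$ as a subgroup
of index less than $q^2$. Using a connection set inside this subgroup, we get
from Corollary \ref{c:space} that
\[
\beta(\Z_2^N)\leq q^2\beta(\F_q^M)\leq2^{N/2}q^{300J^2+2}
=2^{N/2+O(\log^3N)}.
\]

For Theorem \ref{t:other}(ii), write $\Gamma$ as a product of
$\rho=o(\log n/\log\log n)$ cyclic groups. Choose a prime $q$ between
$(2\log^2n)^{26}$ and twice this number, and let $M$ be the largest even
integer not exceeding $\log_{3q}n-\rho$. Then $M=O(\log n/\log\log n)$ and
$q^M\geq n\,3^{-M}(3q)^{-\rho-2}=n^{1-o(1)}$. Corollary \ref{c:space}, with
$\kappa=2$ and $J=\lceil\log_2M\rceil$, and Lemma \ref{l:digits} give
$\beta(\Gamma)\leq n\,q^{-M/2+300J^2}=n^{1/2+o(1)}$. The matching lower bound
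holds for all triangle-free graphs \cite{AKS}. This completes both proofs.

\begin{rem}
In a triangle-free graph the degree $d$ is at most $\alpha$, while
$n/\alpha\leq\chi\leq d+1$. So the graphs above have $d=n^{1/2+o(1)}$ and
chromatic number $d^{1-o(1)}$. In particular, triangle-free circulants can come
within a factor $d^{o(1)}$ of the greedy bound on the chromatic number.
\end{rem}

\section{Discussion}
Our results determine the exponent, but unlike the theorem of \cite{ABK} for
regular graphs, they fall short of the order of magnitude $\sqrt{n\log n}$. For
binary groups the loss comes from the number of lifting steps, each of which
multiplies the number of covering subgroups by $q$. For cyclic groups there is
a further constant factor for every digit in Lemma \ref{l:digits}. We expect
that both losses can be mostly avoided.

\begin{conj}
There is a constant $C$ such that $R^{\mathrm{cyc}}(3,t)\geq t^2/(\log t)^C$
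for all sufficiently large $t$.
\end{conj}

For larger cliques, Brada\v{c} \cite{Bra} has recently shown that
$R(k,t)=t^{k-1+o(1)}$ for every fixed $k$. His graphs are obtained by ordering
and randomly sampling the vertices of a geometric construction, and both
operations destroy its symmetry. It would be interesting to know whether
vertex-transitive graphs attain the exponent $k-1$ when $k\geq4$. The present
argument does not answer this. Nor does it settle the conjecture of \cite{ABK}
that regular graphs attain $R(k,t)$ up to a factor depending only on $k$.

\end{document}
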